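\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\defn[1]{{\bf #1}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\oM}{\overline M}
\newcommand{\wt}{\widetilde}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ord}{\operatorname{ord}}
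\newcommand{\dv}{\operatorname{div}}
\newcommand{\Mor}{\operatorname{Mor}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\codim}{\operatorname{codim}}

\title[Kodaira dimension of spaces of stable maps]%
{Moduli of stable maps to hypersurfaces and their Kodaira dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We study the birational geometry of the spaces $\oM_{0,0}(X,e)$ of genus
  zero stable maps to a general hypersurface $X\subset\bP^n$ of degree
  $d\le n-2$. For $d\ge7$ and $n\ge 10^7d$, we show that these stacks and
  their weighted versions have canonical singularities for every $e$. We
  then compute the Kodaira dimension for all large $d$ and all $n$ and $e$:
  it is $-\infty$, zero, or maximal according to the sign of
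  $d(de+1)-(n+1)(e+1)$. With no lower bound on $d$, we prove that the spaces
  are of general type for every $e$ if $n\le\binom{d+1}2-6$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Gromov--Witten invariants and their descendants are integrals over the spaces
of stable maps to a variety. The virtual fundamental class allows one to
compute them while knowing little about the spaces themselves. For example,
Alexeev and Guy \cite{AG} attach weights to the marked points and show that a
change of weights is a sequence of blowups along complete intersections,
however singular the spaces may be. This leaves two questions on which the
weights have no effect: how singular are the spaces, and what is their
birational type?

The basic test case is that of rational curves of degree $e$ on a general
hypersurface $X\subset\bP^n$ of degree $d\le n-2$. The space $\oM_{0,0}(X,e)$
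is irreducible of the expected dimension, by Harris--Roth--Starr \cite{HRS}
and Riedl--Yang \cite{RY}. When $n$ is at least about $d^2$, it is rationally
connected \cite{HS,StarrRSC}. For smaller $n$, J.~Starr \cite{Starr} found
that the canonical class is usually big, and he raised the problem of
determining the Kodaira dimension. The difficulty is that a section of a
multiple of the canonical class need not stay regular on a resolution. Starr
proved that the stack has canonical singularities for $e\le n-d$, that is,
for finitely many degrees on each $X$.

In this paper, we treat all degrees. Put
\[
  \lambda=d(de+1)-(n+1)(e+1).
\]
We prove that \emph{for $d\ge 2\cdot10^7$, every $n\ge d+2$ and every
$e\ge1$, the space $\oM_{0,0}(X,e)$ is of general type if $\lambda>0$, has
Kodaira dimension $0$ if $\lambda=0$, and has Kodaira dimension $-\infty$ if
$\lambda<0$.} In particular, the spaces of curves of large degree are of
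general type exactly when $n\le d^2-2$. We give two arguments, whose ranges
overlap when $d$ is large.

The first one works for $d+2\le n\le\binom{d+1}2-6$, with no further
condition on $d$, and it ignores the singularities. We degenerate $X$ to the
union of three hyperplanes and a hypersurface of degree $d-3$. One component
of the limit of $\oM_{0,0}(X,e)$ consists of chains of lines which wind
around the three hyperplanes. It is a tower of fibrations in complete
intersections of general type, and the semicontinuity of plurigenera does the
rest.

The second argument works for $d\ge7$ and $n\ge10^7d$, and it shows that the
singularities are canonical for all $e$. We first prove a local criterion: a
system of equations defines a rational singularity if every singular linear
combination of the equations has a Taylor coefficient of large tensor rank.
Next, we write down one hypersurface on which the criterion can be checked
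for all rational curves at once. Only derivatives of order at most seven
enter, which is why the bound on $n$ is linear in $d$. The result passes to
general hypersurfaces, and to the weighted spaces of \cite{AG}.

Several of the tools come from earlier work. The condition for a line in a
reducible hypersurface to survive a smoothing goes back to S.~Katz
\cite{Katz}. The induction on the components of a curve through the
evaluation map is modeled on \cite{HRS}. The criterion combines Weyl
differencing, as used by Birch \cite{Birch}, with a theorem of Aizenbud and
Avni \cite{AA}. The quadratic weights in Section~\ref{sec:special} imitate
Strassen's degeneration of the matrix multiplication tensor \cite{Strassen}.

\medskip
Apart from \cite{Starr}, the closest results we know of are the following.
Beheshti \cite{Beheshti} proved that the sweeping components of the space of
smooth rational curves are not uniruled for $(n+1)/2\le d\le n-3$. For
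general $X$ she obtained non-uniruledness also when $d$ is at least about
$e\sqrt n$. Glas and Hase-Liu \cite{GH} used the circle method to prove that
the spaces of maps from a smooth curve have terminal singularities. Their
theorem holds for every smooth $X$, but it needs $n$ to be exponentially
large in $d$, far from the range where $\lambda$ can be positive.

Our main result is Theorem~\ref{thm:main}. It is incomplete for small $d$,
and Remark~\ref{rem:open} lists the cases which it leaves out.

\section{Moduli of stable maps to a hypersurface}\label{sec:moduli}

We work over $\bC$. We set $N=n+1$ and $V=\bC^N$, and $\bP^n$ is the space of
lines in $V$. The plurigenera $P_m$ and the Kodaira dimension $\kappa$ of a
variety are those of a smooth projective model. A statement about a general
hypersurface holds on a dense open set, which may depend on $e$ and on the
weights. Thus, a very general hypersurface satisfies all of our statements
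simultaneously.

\begin{definition}
  Let $X=\{F=0\}\subset\bP^n$ have degree $d$, and let $e\ge1$. For a weight
  data $A=(a_1,\dots,a_m)$ with $0<a_i\le1$, we denote by $\oM_{0,A}(X,e)$
  the stack of \defn{$A$-stable maps} of genus zero and degree $e$, see
  \cite[\S1]{AG}. When there are no marked points, we write $\cM_e(X)$ for
  the stack and $M_e(X)$ for its reduced coarse moduli space. The
  \defn{expected dimension} of $\cM_e(X)$ is
  \[
    v_e=(N-d)e+n-4 .
  \]
\end{definition}

The stack $\oM_{0,A}(\bP^n,e)$ is proper and Deligne--Mumford \cite{AG}. It
is smooth, since the marked points are smooth points of the curve and genus
zero maps to $\bP^n$ are unobstructed. Inside it, $\oM_{0,A}(X,e)$ is the
zero scheme of the section $f^*F$ of the vector bundle $\pi_*f^*\cO(d)$ of
rank $de+1$. Here $\pi$ is the universal curve and $f$ is the universal map.

We will use three known results.

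\begin{theorem}[\cite{RY}]\label{thm:RY}
  If $n\ge d+2$ and $X$ is general, then $\cM_e(X)$ is irreducible of
  dimension $v_e$.
\end{theorem}

Let $H$ be the class of the divisor of maps to $\bP^n$ whose image meets a
fixed linear space of codimension two. Let $\Delta_i$, $1\le i\le e/2$, be
the boundary divisor on which the degree splits as $i+(e-i)$. These classes
span $\Pic\cM_e(\bP^n)\otimes\bQ$ by \cite{P1}. The next formula follows by
adjunction from \cite{P2}.

\begin{theorem}[\cite{Starr}]\label{thm:K}
  If $\cM_e(X)$ has pure dimension $v_e$, then in
  $\Pic\cM_e(X)\otimes\bQ$ its canonical class is
  \[
    \frac{\lambda}{2e}\,H+\sum_{1\le i\le e/2}
    \left(\frac{(N-d)\,i(e-i)}{2e}-2\right)\Delta_i .
  \]
\end{theorem}

\begin{theorem}[\cite{Takayama}]\label{thm:Tak}
  Let $\cY$ be a variety, projective and surjective over a smooth curve, with
  irreducible general fiber $\cY_t$. Then $P_m(T)\le P_m(\cY_t)$ for every
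  $m$ and every irreducible component $T$ of any fiber. In a smooth
  projective family the plurigenera are constant.
\end{theorem}

For $n\ge d+2$, fix a dense open set $\cU_e$ of hypersurfaces over which
Theorem~\ref{thm:RY} holds and the spaces $M_e(X)$ have a simultaneous
resolution. The plurigenera of $M_e(X)$ are constant on $\cU_e$.

\begin{lemma}[Specialization]\label{lem:spec}
  Let $X_t=\{P=tF\}$ be a pencil which meets $\cU_e$, and let
  $T\subset M_e(\bP^n)$ be an irreducible subvariety of dimension $v_e$.
  Suppose that at some point of $T\times\{0\}$ there is an irreducible
  analytic germ $\cW\subset M_e(\bP^n)\times\bA^1$ of dimension $>v_e$ with
  $\cW_0\subset T$ and $\cW_t\subset M_e(X_t)$ for all $t$. Then
  $P_m(T)\le P_m(M_e(X))$ for all $m$ and all $X\in\cU_e$.
\end{lemma}
\begin{proof}
  For dimension reasons, $t$ is not constant on $\cW$, and $\cW_0$ is Zariski
  dense in $T$. Let $\cY$ be an irreducible component of
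  $\{(f,t):f\in M_e(X_t)\}$ containing $\cW$. Its general fiber has dimension
  at least $v_e$, so it is the whole of $M_e(X_t)$. Hence all fibers of $\cY$
  have dimension $v_e$, and the closure of $T$ is a component of $\cY_0$.
  Now apply Theorem~\ref{thm:Tak}.
\end{proof}

\section{Chains of lines and complete intersections}\label{sec:chains}

\begin{theorem}\label{thm:chains}
  Let $d+2\le n\le\binom{d+1}2-6$, and let $X$ be general. Then $M_e(X)$ is
  of general type for every $e\ge1$.
\end{theorem}

The inequalities force $d\ge5$, and we assume them throughout this section.
Let $x_0,x_1,x_2$ be three of the homogeneous coordinates, with indices taken
modulo $3$. Let $F$ and $G$ be general forms of degrees $d$ and $d-3$. We will
use the pencil
\[
  X_t=\{x_0x_1x_2\,G=tF\}.
\]
Put $H_i=\{x_i=0\}$ and $\Lambda_i=H_i\cap H_{i+1}\simeq\bP^{n-2}$, and let
$\Lambda_i^\circ\subset\Lambda_i$ be the open set where $x_{i+2}G\ne0$.

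\begin{definition}
  A \defn{link} is a pair
  $(p,q)\in\Lambda_{i-1}^\circ\times\Lambda_i^\circ$ such that $G$ divides
  $F$ on the line $\overline{pq}$. We denote the variety of links by $W_i$.
  The varieties of \defn{first links} and of \defn{last links} are
  \[
    W_i'=\{(p,q)\in W_i: F(p)=0\},\qquad W_i''=\{(p,q)\in W_i: F(q)=0\}.
  \]
\end{definition}

The line $\overline{pq}$ lies in $H_i$ and in no other component of $X_0$.

\begin{lemma}\label{lem:links}\quad
  \begin{enumerate}
  \item The general fibers of $W_i\to\Lambda_{i-1}$ and
    $W_i''\to\Lambda_{i-1}$ are irreducible and of general type, of
    dimensions $n+1-d$ and $n-d$ respectively.
  \item Every component of $W_i$ and of $W_i'$ dominates $\Lambda_i$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  (1) Fix $p\in\Lambda_{i-1}^\circ$. For $q\in\Lambda_i$, expand
  \[
    \frac{F(p+\tau q)}{G(p+\tau q)}=\sum_{k\ge0}c_k(q)\,\tau^k ,
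  \]
  so that $c_k$ is a form of degree $k$ on $\Lambda_i$. The form $G$ divides
  $F$ on $\overline{pq}$ iff this series is a polynomial of degree at most
  $3$. Since $\deg F=d$, this happens iff $c_4(q)=\dots=c_d(q)=0$. In that
  case $F(q)=c_3(q)G(q)$.

  Because $p\notin\Lambda_i$, the coefficients of $F(p+\tau q)$ are arbitrary
  forms of degrees $0,\dots,d$ on $\Lambda_i$. The $c_k$ are obtained from
  them by an invertible triangular substitution, so they are general as well.
  Thus the two fibers are dense open subsets of general complete
  intersections in $\bP^{n-2}$ of types $(4,\dots,d)$ and $(3,\dots,d)$. The
  canonical sheaf of the first is $\cO\big(\binom{d+1}2-5-n\big)$, which is
  ample. For the second, the twist is larger by $3$.

  (2) Let $F$ and $G$ vary. The conditions defining $W_i$ and $W_i'$ are
  linear in $F$ and of constant rank, so both universal varieties are
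  irreducible. By the computation in (1), with the roles of $p$ and $q$
  exchanged, both dominate $\Lambda_i\times\{(F,G)\}$. These maps are smooth
  on dense open subsets, and such subsets are dense in the fibers over a
  general $(F,G)$.
\end{proof}

\begin{lemma}\label{lem:first}
  The variety $W_1'$ is smooth of dimension $2n-2-d$, and each of its
  components is of general type.
\end{lemma}
\begin{proof}
  Let $B_0$ be the variety of pairs $(p,L)$, where $p\in\Lambda_0$ and
  $L\subset H_1$ is a line through $p$. Let $B\to B_0$ be the projective
  bundle of effective divisors $Z\subset L$ of degree $d-3$. The equations
  \[
    G|_Z=0,\qquad F|_{Z+p}=0
  \]
  are sections of vector bundles on $B$ of ranks $d-3$ and $d-2$, and these
  bundles are generated by such sections. So the zero locus $W$ is smooth and
  projective, of dimension $2n-2-d$. Its universal version is a vector bundle
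  over $B$. It follows that $W_1'$, embedded by $L=\overline{pq}$ and
  $Z=\dv G|_L$, is a dense open subset of $W$.

  Let $h$ be the hyperplane class of $p$, and $\sigma$ the Pl\"ucker class of
  $L$. The relative tangent bundle of $B_0\to\Lambda_0$ has first Chern class
  $(n-2)(\sigma-h)+\sigma$. Hence $K_{B_0}=-(n-1)\sigma-h$.

  On the universal line $\pi$ over $B$, the sheaf $\cO(d-3)(-Z)$ is the
  pullback of a line bundle $\epsilon$ on $B$. We have
  $T_{B/B_0}=\pi_*\cO_Z(Z)$, and the first equation is a section of
  $T_{B/B_0}\otimes\epsilon$. The second is a section of the quotient of
  $\pi_*\cO(d)$ by $\pi_*\big(\cO(3)(-p)\big)\otimes\epsilon$. The first Chern
  class of this quotient is $\binom{d+1}2\sigma-(6\sigma-3h)-3\epsilon$. By
  adjunction,
  \[
    K_W=\Big(\tbinom{d+1}2-5-n\Big)\sigma+2h+(d-6)\epsilon .
  \]
  The class $\sigma$ is big on each component of $W$, since a first link is
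  determined by its line. The form $G$ gives a section of $\epsilon$, and the
  equation of $Z$, evaluated at $p$, gives a section of $(d-3)h-\epsilon$.
  Neither vanishes on $W_1'$. So $2h+(d-6)\epsilon$ is effective, both for
  $d\ge6$ and for $d=5$, and $K_W$ is big.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chains}]
  For $e=1$, the variety of lines is smooth by Bertini's theorem, and its
  canonical class is ample by Theorem~\ref{thm:K}. Let $e\ge2$. Consider the
  sequences $(p_0,\dots,p_e)$ with
  \[
    (p_0,p_1)\in W_1',\qquad (p_{i-1},p_i)\in W_i\ \ (1<i<e),\qquad
    (p_{e-1},p_e)\in W_e''.
  \]
  We require $(p_0,p_1)$ to lie in a fixed component of $W_1'$. For $0<i<e$,
  we require $p_i$ to lie in a dense open subset of $\Lambda_i$ over which
  the next variety of links is smooth, with fibers as in
  Lemma~\ref{lem:links}(1).

  By Lemmas~\ref{lem:links} and \ref{lem:first}, these sequences form an
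  irreducible variety $T$ of dimension
  \[
    (2n-2-d)+(e-2)(n+1-d)+(n-d)=v_e .
  \]
  A fibration whose base and general fiber are of general type has a total
  space of general type \cite{Viehweg}. Therefore $T$ is of general type.

  A point of $T$ defines a stable map $f:C\to X_0$, where $C$ is the chain of
  the lines $L_i=\overline{p_{i-1}p_i}\subset H_i$. The cyclic order of the
  hyperplanes orients the chain. So $f$ has no automorphisms and determines
  the sequence, and we may regard $T$ as a subset of $M_e(\bP^n)$.

  It remains to construct the germ $\cW$ of Lemma~\ref{lem:spec}. Let $U$ be
  a small analytic neighborhood of $f$ in $M_e(\bP^n)$. It is smooth of
  dimension $v_e+de+1$. The coordinates $x_0$ and $x_{e+1}$ have simple zeros
  at the smooth points $p_0$ and $p_e$ of $C$ respectively, and these zeros
  extend to sections $z',z''$ of the universal curve over $U$. Put
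  $Z=\dv G+z'+z''$. This is a relative Cartier divisor on which $x_0x_1x_2G$
  vanishes. The sheaf $\cO(d)(-Z)$ has positive degree on every component of
  $C$, so its direct image is a vector bundle of rank $de+1-\deg Z$.

  On $U\times\bA^1$, first impose the $\deg Z$ equations $F|_Z=0$. On the
  resulting locus, $x_0x_1x_2G-tF$ is a section of the bundle just described,
  and we set it equal to zero. We have used $de+1$ equations in all. Hence a
  component $\cW$ of their zero set at $(f,0)$ has dimension at least
  $v_e+1$, and $\cW_t\subset M_e(X_t)$.

  A map in $\cW_0$ lands in $X_0$. No component of $X_0$ contains two
  consecutive lines $L_i$, so no node of $C$ is smoothed. The map is
  therefore a chain of lines in the same hyperplanes, and the equations
  $F|_Z=0$ say that it belongs to $T$. Lemma~\ref{lem:spec} completes the
  proof.
\end{proof}

\section{Tensor rank and rational singularities}\label{sec:rank}

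\begin{definition}
  Let $U$ be a smooth variety, and let $\phi:U\to\bA^r$ vanish at $x$.
  Following \cite{AA}, we say that $\phi$ is \defn{FRS at $x$} if the scheme
  $\phi^{-1}(0)$ has codimension $r$ and rational singularities at $x$.
\end{definition}

A complete intersection with rational singularities is normal and
Gorenstein, so its singularities are canonical. We recall three theorems of
Elkik \cite{Elkik}. If a Cartier divisor has rational singularities, then so
does the ambient scheme along it. The source of a flat morphism has a rational
singularity at a point if the base and the fiber do. For a flat morphism, the
set of points at which the fiber has a rational singularity is open.

\begin{lemma}\label{lem:FRS}\quad
  \begin{enumerate}
  \item If $\iota:U'\to U$ is a morphism of smooth varieties and
    $\phi\circ\iota$ is FRS at $y$, then $\phi$ is FRS at $\iota(y)$.
  \item If $\phi_1(u_1)$ and $\phi_2(0,u_2)$ are FRS at the origin, then so
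    is the map $\big(\phi_1(u_1),\phi_2(u_1,u_2)\big)$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  (1) Replacing $U$ by $U'\times U$, we can assume that $\iota$ is an
  embedding. By counting dimensions, the components of $\phi$ and local
  equations of $U'$ form a regular sequence. Apply the first theorem of Elkik
  repeatedly.

  (2) The scheme $\{\phi_2=0\}$ is flat over the $u_1$-space at the origin,
  since its fiber has the expected codimension. Restrict it to
  $\{\phi_1=0\}$ and apply the second theorem of Elkik.
\end{proof}

The following invariant is called the geometric rank in \cite{KMZ}.

\begin{definition}
  Let $T$ be a multilinear form on $U_1\times\dots\times U_k$, $k\ge2$. Its
  \defn{rank} $\rk T$ is the codimension of the cone
  \[
    Z(T)=\{(h_1,\dots,h_{k-1}):T(h_1,\dots,h_{k-1},\,\cdot\,)=0\}.
  \]
\end{definition}

\begin{lemma}\label{lem:rank}
  The rank is additive in direct sums and does not increase under
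  specialization. If $T'$ is the restriction of $T$ to subspaces
  $U_i'\subset U_i$, then
  \[
    \rk T-\sum_{i=1}^k\codim U_i'\ \le\ \rk T'\ \le\ \rk T .
  \]
\end{lemma}
\begin{proof}
  The cone of a direct sum is the product of the cones, and the dimension of
  cones is upper semicontinuous in families. Let $Z$ be the intersection of
  $Z(T)$ with $\prod_{i<k}U_i'$. Its codimension in this product is at most
  $\rk T$. It is cut out in $Z(T')$ by $\codim U_k'$ homogeneous equations.
  Both inequalities follow.
\end{proof}

For a polynomial $\psi$, we denote by $D^k\psi(x)$ the $k$-linear form of its
derivatives of order $k$ at $x$.

\begin{theorem}[Rank criterion]\label{thm:criterion}
  Let $\phi:\bA^M\to\bA^r$ be a polynomial map with $\phi(0)=0$. Suppose
  that for every nonzero linear form $p$ on $\bA^r$ with $D^1(p\phi)(0)=0$
  there is an integer $k\ge2$ such that
  \[
    \rk D^k(p\phi)(0)>(k-1)\,2^k\,r .
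  \]
  Then $\phi$ is FRS at the origin.
\end{theorem}
\begin{proof}
  The map is defined over a finitely generated field $k_0$. The hypothesis is
  a constructible condition, so it holds over every extension of $k_0$. By
  \cite[Thm.~3.4]{AA}, $\phi$ is FRS at $0$ provided that every finite
  extension of $k_0$ lies in a nonarchimedean local field $E$ with the
  following property: the image under $\phi$ of the Haar measure on some ball
  $B\subset E^M$ about $0$ has a continuous density.

  We verify the property for any such $E\supset k_0$. Let $\chi$ be a
  nontrivial additive character of $E$, and write $\bE$ for averages. By
  Fourier inversion, it suffices to show that
  \[
    I(p)=\bE_{u\in B}\,\chi\big(p\phi(u)\big)
  \]
  is integrable on $E^r$. The set $\Sigma\subset E^r$ of vectors of norm one
  is compact and open. So it is enough to find, for every $p_0\in\Sigma$, a
  neighborhood $Q$ and a number $c>r$ such that, for each sufficiently small
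  $B$,
  \begin{equation}\label{eq:decay}
    \bE_{p\in Q}\,|I(\xi p)|=O(|\xi|^{-c})
    \quad\text{as }\xi\in E,\ |\xi|\to\infty .
  \end{equation}

  We use the stationary phase bound
  \begin{equation}\label{eq:phase}
    \big|\bE_{u\in B}\,\chi(\xi\Psi(u))\big|\le
    \Prob_{u\in B}\big(\|\nabla\Psi(u)\|\le C|\xi|^{-1/2}\big),
  \end{equation}
  valid for large $|\xi|$, uniformly for polynomials $\Psi$ with bounded
  degree and coefficients. To see it, cut $B$ into balls whose radius is a
  small multiple of $|\xi|^{-1/2}$. On each ball, $\chi(\xi\Psi)$ is a
  constant times a character, and the character is nontrivial unless the
  gradient is as small as stated. If $D^1(p_0\phi)(0)\ne0$, then
  \eqref{eq:decay} follows at once.

  Otherwise, take $k$ as in the hypothesis, and put $T=D^k(p_0\phi)(0)$ and
  $\rho=\rk T$. Write $\Delta_h\psi(u)=\psi(u+h)-\psi(u)$ and
  $\Psi=\Delta_{h_1}\cdots\Delta_{h_{k-1}}(p\phi)$. Since $B$ is a group,
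  repeated use of the Cauchy--Schwarz inequality gives
  \[
    |I(\xi p)|^{2^{k-1}}\le\bE_{h\in B^{k-1}}\,\bE_{u\in B}\,\chi(\xi\Psi).
  \]
  By \eqref{eq:phase} and H\"older's inequality,
  \begin{equation}\label{eq:weyl}
    \big(\bE_{p\in Q}|I(\xi p)|\big)^{2^{k-1}}\le
    \Prob_{p,h,u}\big(\|\nabla_u\Psi\|\le C|\xi|^{-1/2}\big).
  \end{equation}

  Let $\mathfrak a$ be the ideal in the variables $(p,h,u)$ generated by the
  components of $\nabla_u\Psi$. Restrict it to the affine space where
  $p=p_0$, $u=0$, and $h$ lies in a $\rho$-dimensional linear space meeting
  $Z(T)$ only at the origin. There, the generators are the components of
  $T(h_1,\dots,h_{k-1},\cdot)$ plus terms of degree at least $k$. So the
  restricted ideal has the same integral closure at the origin as the
  $(k-1)$st power of the maximal ideal, and its log canonical threshold is
  $\rho/(k-1)$. Restriction to a smooth subvariety does not increase the
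  threshold \cite[\S9.5]{Laz}. Hence the threshold of $\mathfrak a$ at
  $(p_0,0,0)$ exceeds some number $c'>2^kr$.

  On a log resolution one sees that $\|\nabla_u\Psi\|^{-c'}$ is integrable
  over the $E$-points near $(p_0,0,0)$. So the right side of \eqref{eq:weyl}
  is $O(|\xi|^{-c'/2})$, and \eqref{eq:decay} holds with $c=c'/2^k$.
\end{proof}

\section{A special hypersurface}\label{sec:special}

In this section and the next, $d\ge7$ and $n\ge10^7d$. We number the
coordinates $x_1,\dots,x_N$, and we put
\[
  \delta=d-7,\qquad w=28000\,d,\qquad K=\lfloor N/100\rfloor .
\]
Then $21(w+2K)<N/2-1$ and $2N^2d\le K^3$.

\subsection{The equation}
Choose three disjoint sets $Y_1,Y_2,Y_3$ of coordinates. Each $Y_j$ consists
of seven \defn{groups} $y^0,\dots,y^6$, and each group consists of $w+2K$
coordinates $y^l_1,y^l_2,\dots$. Let $\cG_j$ be the set of the forms
\[
  x_c^{\delta-a}\sum_{x_i\notin Y_j}z^i\,x_i^a,\qquad
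  x_c\notin Y_j,\quad 0\le a\le\delta,\quad z\in\{1,\dots,2N\}.
\]
It has at most $K^3$ elements. We list them, with repetitions if necessary,
as $g_{\mathbf k}$, where $\mathbf k=(k_1,k_2,k_3)\in\{0,\dots,K-1\}^3$. In
terms of the groups of $Y_j$, set
\[
  F_j=\sum_{\mathbf k}\sum_{m=1}^w g_{\mathbf k}\;y^0_m
  \prod_{l=1}^3 y^{2l-1}_{m+k_l}\,y^{2l}_{m+2k_l}.
\]

\begin{definition}
  Let $\cL$ be the span of the monomials of degree $d$ which involve at most
  one of the coordinates in $Y=Y_1\cup Y_2\cup Y_3$. The \defn{special
  hypersurface} $X^*$ is given by
  \[
    F=F_1+F_2+F_3+F',\qquad F'\in\cL\text{ general}.
  \]
\end{definition}

Since $\cL$ contains all the $x_i^d$, the hypersurface $X^*$ is smooth by
Bertini's theorem.

\begin{lemma}\label{lem:polar}
  For all $x\in V\setminus0$ and $2\le k\le6$, one has $\rk D^kF(x)\ge w$.
\end{lemma}
\begin{proof}
  It is enough to show that for a fixed $x$ the inequality fails in
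  codimension at least $N$ in $\cL$. Say $x_c\ne0$. Let $W\subset V$ be the
  subspace on which $x_c$ and the coordinates in $Y$ vanish, so that
  $n_0=\dim W\ge N/2$. Using the monomials divisible by $x_c^{d-k}$, we see
  that $F'\mapsto D^kF(x)|_W$ maps $\cL$ onto $\Sym^kW^*$.

  Let $T\in\Sym^kW^*$ have rank less than $w$. The intersection of $Z(T)$
  with the diagonal is the singular locus of the form $T$, so this locus has
  dimension greater than $n_0-w$. It therefore contains a family of linearly
  independent triples of dimension at least $3(n_0-w)$. On the other hand,
  being singular at three given independent vectors imposes at least
  $3(n_0-3)$ linear conditions on a form. Hence such forms $T$ have
  codimension at least $3(n_0-w)-9\ge N$.
\end{proof}

\subsection{Functionals on binary forms}
Let $R_m$ be the space of forms of degree $m$ in $s,t$. Fix $e\ge1$, and put
\[
  \nu=\lfloor e/35\rfloor,\qquad b=7\nu .
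\]
Note that $b+\nu\le e-1$ and $5b\le6(e-1)$.

\begin{definition}
  An \defn{annihilator} of a linear functional $p$ on $R_m$ is a nonzero form
  $B$ such that $p(B\cdot R_{m-\deg B})=0$.
\end{definition}

\begin{lemma}\label{lem:hankel}
  If a functional $q$ on $R_{7(e-1)}$ has no annihilator of degree $b$, then
  the $7$-linear form $q(u_0u_1\cdots u_6)$ on $R_{e-1}$ has rank at least
  $\nu+1$.
\end{lemma}
\begin{proof}
  Set $s=1$ and $D=7(e-1)-b$. The map $B\mapsto\big(q(Bt^i)\big)_{0\le i\le D}$
  is injective on $R_b$. So the first index $i$ with $q(Bt^i)\ne0$ takes
  $b+1$ different values as $B$ varies. Only $b$ indices lie outside the
  interval $[\nu,D-6\nu]$. Choose $B$ whose first index $i$ lies inside it.

  We can write $i-\nu=a_0+\dots+a_6$ with $0\le a_0\le e-1-b-\nu$ and
  $0\le a_l\le e-1-\nu$ for $l\ge1$. Restrict the form to
  $u_0=Bt^{a_0}v_0$ and $u_l=t^{a_l}v_l$, where the $v_l$ are polynomials of
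  degree at most $\nu$. Replace $v_l(t)$ by $v_l(\varepsilon t)$, divide by
  $\varepsilon^\nu$, and let $\varepsilon\to0$. The limit is a nonzero
  multiple of the coefficient of $t^\nu$ in $v_0\cdots v_6$. Its cone is
  given by $v_0\cdots v_5\equiv0\pmod{t^{\n u+1}}$, and has codimension
  $\nu+1$. We conclude by Lemma~\ref{lem:rank}.
\end{proof}

\begin{lemma}\label{lem:choose}
  Let $f=(f_1,\dots,f_N)$ be forms of degree $e$ without common zeros. Let
  $p'$ be a functional on $R_{de-7}$ with no annihilator of degree at most
  $4b$. Then for some $j$ and some $g\in\cG_j$, the functional
  $p'(g(f)\,\cdot\,)$ on $R_{7(e-1)}$ has no annihilator of degree $b$.
\end{lemma}
\begin{proof}
  Choose $c$ with $\alpha=f_c\ne0$. By symmetry, we may assume that
  $x_c\notin Y_1\cup Y_2$. If $p'(\alpha^\delta\,\cdot\,)$ has no annihilator
  of degree $b$, take the element of $\cG_1$ with this $c$ and $a=0$, $z=1$.

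  Otherwise, let $B$ be such an annihilator. The space $R_{de-7}$ surjects
  onto the functions on the finite scheme $\dv(B\alpha^\delta)$, after we
  trivialize $\cO(1)$ there, and $p'$ descends to these functions. For a
  functional $q$ on them, let $S(q)$ be the smallest subscheme through which
  it factors. Multiplying $q$ by a form $\beta$ replaces $S(q)$ by the
  positive part of $S(q)-\dv\beta$.

  Put $S_a=S(\alpha^{\delta-a}p')$. Then
  \[
    \deg S_0\le b,\qquad \deg S_{a+1}\le\deg S_a+e,\qquad\deg S_\delta>4b .
  \]
  So there is an $a\ge1$ with $4b<\deg S_a\le4b+e$.

  At each point of $S_a$ some $f_i$ is nonzero, and $x_i$ lies outside $Y_1$
  or outside $Y_2$. So for $j=1$ or $j=2$, at least half of the degree of
  $S_a$ is carried by points at which $\beta_z=\sum_{x_i\notin Y_j}z^if_i^a$
  is a nonzero polynomial in $z$. Each of these polynomials has at most $N$
  roots. Hence for some $z\in\{1,\dots,2N\}$, at least a quarter of the degree
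  of $S_a$ is carried by points where $\beta_z\ne0$.

  For the corresponding $g\in\cG_j$, the divisor $S=S(g(f)p')$ satisfies
  $b<\deg S\le4b+e$. Since $5b\le6(e-1)$, the space $R_{7(e-1)-b}$ surjects
  onto the functions on $S$. An annihilator of degree $b$ would thus vanish on
  $S$, which is impossible.
\end{proof}

\subsection{Maps with one fixed value}
For use in Lemma~\ref{lem:descent}, we allow the maps to move only along a
subspace of $V$.

\begin{proposition}\label{prop:pointed}
  Let $f\in R_e\otimes V$ define a morphism $\bP^1\to X^*$. Let $V'\subset V$
  be a subspace of codimension at most $4$ such that $D^1F|_{V'}$ vanishes
  nowhere on the image of $f$. Then the map
  \[
    \phi:R_{e-1}\otimes V'\to R_{de-1},\qquad\phi(u)=F(f+su)/s,
  \]
  is FRS at the origin.
\end{proposition}
\begin{proof}
  We apply Theorem~\ref{thm:criterion} with $r=de$. Let $p\ne0$ be a
  functional on $R_{de-1}$ which kills the linear term $D^1F(f)\cdot u$. This
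  term surjects onto the functions on any divisor of degree at most $e$. So
  $p$ has no annihilator of degree at most $e$. Put $p'=p(s^6\,\cdot\,)$.

  \emph{Case 1: $p'=0$.} Let $k\le6$ be minimal such that $s^k$ annihilates
  $p$. Then $k>e$. Setting $t=1$, we see that $p\phi$ is a linear combination
  of the coefficients of $s,\dots,s^k$ in $F(f+su)$, in which the last one
  occurs. So the restriction of $D^k(p\phi)(0)$ to $t^{e-1}\otimes V'$ is a
  nonzero multiple of $D^kF(x)|_{V'}$, where $x=f(0,1)$. By
  Lemmas~\ref{lem:rank} and \ref{lem:polar},
  \[
    \rk D^k(p\phi)(0)\ge w-24>5\cdot2^6\cdot5d\ge(k-1)2^k\,de .
  \]

  \emph{Case 2: $p'\ne0$.} An annihilator of $p'$ has degree greater than
  $\max(0,e-6)$, and hence greater than $4b$. Take $j$ and
  $g=g_{\mathbf k^0}$ from Lemma~\ref{lem:choose}.

  Define $\phi$ on all of $R_{e-1}\otimes V$ by the same formula, and
  restrict the seven arguments of $D^7(p\phi)(0)$ to the directions of the
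  seven groups of $Y_j$. Each monomial of $F-F_j$ involves at most two
  coordinates from $Y_j$, so it contributes nothing. What remains is
  \[
    \sum_{\mathbf k}\sum_{m=1}^w p'\Big(g_{\mathbf k}(f)\;u^0_m
    \prod_{l=1}^3u^{2l-1}_{m+k_l}\,u^{2l}_{m+2k_l}\Big),
    \qquad u^l_i\in R_{e-1}.
  \]
  Rescale $u^0_i$, $u^{2l-1}_i$ and $u^{2l}_i$ by the powers of $\varepsilon$
  with exponents
  \[
    3i^2,\qquad-2(i-k^0_l)^2,\qquad(i-2k^0_l)^2
  \]
  respectively. Since $m^2-2(m+a)^2+(m+2a)^2=2a^2$, the term with index
  $\mathbf k$ is multiplied by $\varepsilon^{2|\mathbf k-\mathbf k^0|^2}$. The
  limit as $\varepsilon\to0$ is the direct sum of $w$ copies of the form
  $p'(g(f)u_0\cdots u_6)$. By Lemma~\ref{lem:hankel}, its rank is at least
  $w(\nu+1)>we/35$.

  Passing from $V$ to $V'$ lowers the rank by at most $7\cdot4e$. Therefore
  \[
    \rk D^7(p\phi)(0)>800\,de-28\,e>6\cdot2^7\,de .\qedhere
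  \]
\end{proof}

\section{Singularities of the moduli spaces}\label{sec:sing}

\begin{proposition}\label{prop:trees}
  Let $C$ be a connected nodal curve of genus zero, $f:C\to X^*$ a morphism,
  and $L=f^*\cO(1)$. Let $V'\subset V$ be a subspace of codimension at most
  $4$ such that $D^1F|_{V'}$ vanishes nowhere on $f(C)$. Then the map
  \[
    H^0(C,L)\otimes V'\to H^0(C,L^d),\qquad u\mapsto F(f+u),
  \]
  is FRS at the origin.
\end{proposition}
\begin{proof}
  Order the components $C_1,C_2,\dots$ so that for $i>1$, the component $C_i$
  meets the union of the earlier ones in a single point $y_i$. Choose any
  point $y_1\in C_1$. Filter $H^0(C,L)$ by the subspaces of sections
  vanishing on $y_1$, on $C_1$, on $C_1\cup C_2$, etc. The graded pieces are
  $L|_{y_1}$ and the $H^0(C_i,L(-y_i))$. Do the same for $L^d$, and split
  both filtrations.

  Our map becomes triangular. The first diagonal entry is
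  $v\mapsto F(f(y_1)+v)$, which is smooth at $0$. Contracted components
  contribute zero spaces. The other diagonal entries are the maps of
  Proposition~\ref{prop:pointed}. Now apply Lemma~\ref{lem:FRS}(2).
\end{proof}

\begin{theorem}[Canonical singularities]\label{thm:sing}
  Let $d\ge7$ and $n\ge10^7d$, and let $X$ be either $X^*$ or a general
  hypersurface. For every $e\ge1$ and every positive weight data $A$, the
  stack $\oM_{0,A}(X,e)$ is a local complete intersection of the expected
  dimension with canonical singularities.
\end{theorem}
\begin{proof}
  Take a point $(C,s_i,f)$ of $\oM_{0,A}(X^*,e)$. The family
  $u\mapsto(C,s_i,f+u)$ maps a neighborhood of $0\in H^0(C,L)\otimes V$ to
  $\oM_{0,A}(\bP^n,e)$. By Proposition~\ref{prop:trees} with $V'=V$ and
  Lemma~\ref{lem:FRS}(1), the $de+1$ equations of $\oM_{0,A}(X^*,e)$ are FRS
  at our point, in an \'etale chart. This proves the statement for $X^*$.

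  As $X$ varies, the stacks $\oM_{0,A}(X,e)$ form a proper family, which is
  flat along the fiber over $X^*$. The third theorem of Elkik gives the
  statement for general $X$.
\end{proof}

To pass to the coarse space, we must also control the automorphisms of stable
maps.

\begin{lemma}\label{lem:descent}
  Every section of $mK_{\cM_e(X^*)}$ defines a regular $m$-canonical form on
  a resolution of $M_e(X^*)$.
\end{lemma}
\begin{proof}
  Let $f:C\to X^*$ be a stable map, with automorphism group $\Gamma$. Let $U$
  be its universal deformation as a map to $\bP^n$, and let $M\subset U$ be
  the locus of maps to $X^*$. We claim that for every $\gamma\ne1$ in
  $\Gamma$ there are functions $\ell_+,\ell_-$ on $U$ such that
  \begin{enumerate}
  \item $\gamma$ multiplies them by mutually inverse scalars different from
    $1$;
  \item the equations of $M$, together with $\ell_+$ and $\ell_-$, are FRS at
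    $f$.
  \end{enumerate}

  Since $C$ is a tree and $f$ is stable, $\gamma$ moves a general point $y$
  of some noncontracted component. Let $y_i=\gamma^iy$, $i\in\bZ/o$, be the
  orbit, with $o\ge2$. Take general linear forms $\alpha_0,\dots,\alpha_3$,
  and let $\tau$ be the value of $\alpha_1/\alpha_0$ at $f(y)$. The $y_i$ are
  simple points of the finite divisor $\alpha_1=\tau\alpha_0$ on $C$. So they
  extend to sections over $U$, which are permuted by $\gamma$. For a
  primitive $o$th root of unity $\eta$, put
  \[
    \ell_+=\sum_i\eta^i\,\frac{\alpha_2}{\alpha_0}\big(f(y_i)\big),\qquad
    \ell_-=\sum_i\eta^{-i}\,\frac{\alpha_3}{\alpha_0}\big(f(y_i)\big).
  \]
  These functions satisfy (1).

  For (2), pull back to the family $f+u$ with $\alpha_0(u)=\alpha_1(u)=0$. On
  it the points $y_i$ do not move, and $\ell_+$, $\ell_-$ are linear functions
  of $\alpha_2(u)$, $\alpha_3(u)$ respectively. They are nonzero: because
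  $H^1(C,\cO_C)=0$, sections of $L$ take arbitrary values on a finite divisor
  in $|L|$. Further, the common kernel $V'$ of the four forms is general, and
  $f(C)$ is a curve, so $V'$ satisfies the hypothesis of
  Proposition~\ref{prop:trees}. Lemma~\ref{lem:FRS} now gives (2).

  The claim shows that $\Gamma$ acts faithfully on $M$. It also shows that
  the subschemes $\{\ell_+=\ell_-=0\}$ and $\{\ell_+=0\}$ of $M$ have
  canonical singularities. Applying inversion of adjunction \cite{Kawakita}
  twice, we find that the pair $(M,\dv\ell_+\ell_-)$ is log canonical at $f$.

  Now let $E$ be a prime divisor on a resolution of $M/\Gamma$, and let
  $\wt E$ be a divisor over $M$ lying above it, with ramification index $k$.
  Let $a$ be the log discrepancy of $\wt E$ with respect to $M$. An invariant
  section $\omega$ of $mK_M$ satisfies
  \[
    k\ord_E\omega+m(k-1)=\ord_{\wt E}\omega\ge m(a-1).
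  \]
  So it suffices to show that $a\ge k$. For $k=1$, this is
  Theorem~\ref{thm:sing}. For $k>1$, let $\gamma$ generate the inertia group
  of $\wt E$. It fixes the center of $\wt E$ pointwise, and we apply the claim
  at a point of this center. By (1), the function $\ell_+\ell_-$ is
  $\gamma$-invariant and vanishes on the center. Hence its order along
  $\wt E$ is a positive multiple of $k$. By log canonicity, $a$ is at least
  this order.
\end{proof}

\section{Kodaira dimension formula}\label{sec:main}

Recall that
\[
  \lambda=d(de+1)-(n+1)(e+1)=(d^2-N)e-(N-d).
\]

\begin{theorem}[Kodaira dimension]\label{thm:main}
  Let $X\subset\bP^n$ be a general hypersurface of degree $d\le n-2$, and let
  $e\ge1$. Assume one of the following:
  \begin{enumerate}
  \item $n\le\binom{d+1}2-6$;
  \item $d\ge7$ and $n\ge10^7d$.
  \end{enumerate}
  Then
  \[
    \kappa\big(M_e(X)\big)=
    \begin{cases}
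      \dim M_e(X)&\text{if }\lambda>0,\\
      0&\text{if }\lambda=0,\\
      -\infty&\text{if }\lambda<0.
    \end{cases}
  \]
  For $d\ge2\cdot10^7$, one of the two assumptions holds for every $n$.
\end{theorem}

We first record two consequences.

\begin{corollary}
  Let $d\ge2\cdot10^7$ and $n\ge d+2$, and let $X$ be very general. If
  $n\le d^2-2$, then $M_e(X)$ is of general type for all
  $e>(n+1-d)/(d^2-n-1)$. If $n\ge d^2-1$, then $\kappa(M_e(X))=-\infty$ for
  all $e$.
\end{corollary}

\begin{corollary}
  In the situation of Theorem~\ref{thm:main}, let $\lambda>0$. Then every
  component of a very general fiber of the evaluation map
  $\oM_{0,m}(X,e)\to X^m$ is of general type.
\end{corollary}
\begin{proof}
  If these fibers are nonempty, their components map generically finitely to
  $M_e(X)$, and the images sweep it out. A subvariety through a very general
  point of a variety of general type is of general type.
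\end{proof}

For $m=2$ this shows that, for large $d$, the bound $n\ge d^2$ for rational
simple connectedness in \cite{StarrRSC} cannot be lowered by more than one.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Under assumption (1), we have $\lambda\ge d^2+d-2N>0$ for all $e$, and the
  statement is Theorem~\ref{thm:chains}. The last sentence of the theorem is
  the inequality $\binom{d+1}2-6\ge10^7d$. So assume (2).

  We start with the lower bounds. Let $T$ be a component of $M_e(X^*)$. It
  has dimension $v_e$ by Theorem~\ref{thm:sing}. By
  Proposition~\ref{prop:trees}, the maps from each fixed nodal curve to $X^*$
  form a space of the expected dimension. Hence $T$ is not contained in the
  boundary, and $H$ and the $\Delta_i$ restrict to effective classes on it.

  In Theorem~\ref{thm:K}, the coefficient of each $\Delta_i$ is at least
  $(N-d)/4-2>0$. If $\lambda=0$, a multiple of the canonical class is
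  therefore effective. If $\lambda>0$, all the coefficients are positive. An
  ample class on $M_e(\bP^n)$ is a combination of $H$ and the $\Delta_i$, so
  the canonical class stays effective when we subtract a small multiple of
  it. Thus the canonical class is big. By Lemma~\ref{lem:descent}, we get
  $\kappa(T)\ge0$ in the first case and $\kappa(T)=v_e$ in the second.

  Place $X^*$ in a general pencil. The spaces $\cM_e(X_t)$ are cut out in
  $\cM_e(\bP^n)\times\bA^1$ by $de+1$ equations, so at a general point of $T$
  the hypothesis of Lemma~\ref{lem:spec} holds. Hence
  $\kappa(M_e(X))\ge\kappa(T)$.

  For the upper bounds, let $\Mor_e\subset\bP(R_e\otimes V)$ be the scheme of
  morphisms $\bP^1\to X$ of degree $e$. It is a $\PGL_2$-torsor over a dense
  open substack of $\cM_e(X)$. So it is irreducible and normal, and its
  canonical sheaf is the pullback of that of $\cM_e(X)$. Being an open subset
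  of the zero scheme of $de+1$ forms of degree $d$, of the expected
  dimension, $\Mor_e$ has canonical sheaf $\cO(\lambda)$.

  A point in the boundary of $\Mor_e$ is the product of a form of some degree
  $i\ge1$ and a point of $\Mor_{e-i}$, where $\Mor_0=X$. By
  Theorem~\ref{thm:RY}, such points have codimension at least
  $i(N-d-1)\ge2$ in the closure of $\Mor_e$. An $m$-canonical form on a
  resolution of $M_e(X)$ gives a section of $\cO(m\lambda)$ on the smooth
  locus of $\Mor_e$. This section extends to the normalization of the
  closure, a projective variety on which $\cO(1)$ is ample. Therefore
  $P_m(M_e(X))\le1$ if $\lambda=0$, and $P_m(M_e(X))=0$ if $\lambda<0$.
\end{proof}

\begin{remark}\label{rem:open}
  We have not tried to optimize the constant $10^7$. For $d<2\cdot10^7$, the
  two ranges of Theorem~\ref{thm:main} need not meet. Outside them, the case
  $n\ge d^2$ is covered by rational connectedness, but we do not settle the
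  remaining values $\binom{d+1}2-6<n<d^2$. We also say nothing about
  $d\ge n-1$, where $\cM_e(X)$ can be reducible.
\end{remark}

\end{document}
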